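\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Spontaneous stochasticity in the zero-noise limit]
{Spontaneous stochasticity in the zero-noise limit of SDEs with a Gaussian H\"older drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Additive Brownian noise makes an ordinary differential equation with H\"older drift strongly well posed. We determine whether uniqueness survives the removal of the noise when the drift is the time-independent, divergence-free Gaussian field of regularity $\alpha$ on the torus of dimension $d\ge3$. The strong solutions converge to a single trajectory if and only if $\alpha\ge1/2$. For $\alpha<1/2$ every zero-noise limit is atomless, and the integral curves issuing from a given point spread at the rate $t^{1/(1-2\alpha)}$. As an application we show that the Kolmogorov equation exhibits anomalous dissipation exactly when $\alpha<1/2$.
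\end{abstract}

\maketitle

\section{Introduction}

Let $b$ be a bounded continuous vector field on $\R^d$ and let $B$ be a $d$-dimensional Brownian motion. We consider the stochastic differential equation (SDE)
\begin{equation}\label{sde}
X_t=x+\int_0^t b(X_s)\,ds+\sqrt{2\kappa}\,B_t,\qquad t\ge0,
\end{equation}
in the limit $\kappa\to0$, in which it formally becomes
\begin{equation}\label{ode}
\dot y=b(y),\qquad y(0)=x .
\end{equation}

Equation \eqref{ode} may have many solutions. For $\kappa>0$, equation \eqref{sde} has exactly one strong solution, by the theorems of Zvonkin \cite{Zv} and Veretennikov \cite{Ve}, which Krylov and R\"ockner \cite{KR} extended to integrable drifts. Ba\~nos, Duedahl, Meyer-Brandis and Proske \cite{BDMP} constructed these solutions by compactness on Wiener space, and obtained their Malliavin differentiability together with a gradient formula for the Kolmogorov equation. The compactness method has since reached critical drifts \cite{RZ}, and the counterexamples in \cite{HR,LZ} show where strong solvability ends.

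All of this concerns a fixed noise intensity. A basic motivation for the theory (see \cite{Fl}) is the question of what the noise selects among the solutions of \eqref{ode} when it is switched off. The question has been answered for several kinds of localised singularities, see e.g.\ \cite{BB,PP}. For the everywhere irregular fields of turbulence one expects the limit to remain random. This is called \emph{spontaneous stochasticity} \cite{BGK}, and it is tied to anomalous dissipation in the Kolmogorov equation \cite{DE}. It is known for Kraichnan's model, where the field is white in time \cite{LR}, and for a number of fields designed for the purpose \cite{DEIJ,CCS,AV,JS}.

What happens for a \emph{typical} H\"older field? The standard model of such a field is the divergence-free Gaussian field whose Fourier coefficients are independent and of size $|k|^{-d/2-\alpha}$. The closest earlier work is that of Colombo, Hess-Childs and Rowan \cite{CHR}, who study \eqref{ode} for a class of random fields containing this one. For $\alpha>1/2$ they prove uniqueness away from the zeros of $b$. For $\alpha<1/2$ they construct, in dimension $d\ge4$, a special member of their class for which uniqueness fails. In that example only one scale acts on a trajectory at any time. They also bound the distance between two solutions by $t^{(1-\alpha)/(1-2\alpha)-o(1)}$ and conjecture that the true exponent is $1/(1-2\alpha)$. To our knowledge it was not known for any $\alpha\le1/2$ and $d\ge3$ whether uniqueness holds for the Gaussian field itself.

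We settle this for all $\alpha\in(0,1)$ and $d\ge3$. If $\alpha\ge1/2$, then \eqref{ode} almost surely has one solution, and the solutions of \eqref{sde} converge to it. If $\alpha<1/2$, then every zero-noise limit is an atomless measure on the solutions of \eqref{ode}, and these solutions spread with exactly the conjectured exponent. For $d=3$ and Kolmogorov's value $\alpha=1/3$, the squared distance between two zero-noise trajectories is $t^{6+o(1)}$ in probability and $t^{9/2+o(1)}$ in the mean. These are the two exponents predicted on physical grounds by Thomson and Devenish \cite{TD}; see also \cite{EB}.

The mechanism, described heuristically in \cite{TD} and \cite[Section 2]{CHR}, is that the large scales of $b$ sweep a particle across the small ones, which then act like a noise. For weak smooth fields this is the diffusion approximation of Kesten and Papanicolaou \cite{KP}. The difficulty here is that all scales act at once. We write $b$ as a white noise superposition of compactly supported eddies, and reveal the eddies in the order in which they are met by a plane moving with the local flow. Let $V^s$ be the part of the field revealed when the plane has reached level $s$. Ahead of the plane $V^s$ is smooth, with a gradient that is integrable along trajectories. We can therefore apply It\^o's formula, in the variable $s$, to the end point of a trajectory of $V^s$:
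\[
\framebox{Eddies revealed along the flow}\;+\;\framebox{It\^o's formula}\;\Rightarrow\;\framebox{Kraichnan pair motion}.
\]
The resulting description has a small relative error uniformly over all small scales. The end point map plays the part of the Zvonkin transformation in \cite{BDMP}, and its coefficients are derivatives with respect to the white noise that generates the drift. The use of a predicted future as a state variable is familiar from Volterra equations \cite{VZ}.

Section \ref{main} contains the main results (Theorems \ref{thm1} and \ref{thm2}) and their proofs. In Section \ref{appl} we apply them to the Kolmogorov equation and to the continuity equation. The white noise representation and two auxiliary computations are given in the appendices.

\section{Main results}\label{main}

Throughout, $d\ge3$, $0<\alpha<1$, and $\T^d=\R^d/2\pi\Z^d$ carries normalised Lebesgue measure. The drift $b$ is the centred periodic Gaussian field with covariance
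\begin{equation}\label{cov}
\EE[b(x)\otimes b(x')]=\sum_{k\in\Z^d\setminus\{0\}}|k|^{-d-2\alpha}\Big(I-\frac{k\otimes k}{|k|^2}\Big)e^{ik\cdot(x-x')} .
\end{equation}
It is stationary, divergence free, and H\"older continuous of every order below $\alpha$.

Let $B,\tilde B$ be Brownian motions such that $b,B,\tilde B$ are independent. We denote by $X^{\kappa,x}$ and $\tilde X^{\kappa,x}$ the $\R^d$-valued strong solutions of \eqref{sde} with the same drift $b$, driven by $B$ and $\tilde B$ respectively. By stationarity we may take $x=0$, and we then omit $x$. The symbols $\PP,\EE$ refer to all the randomness, and $E_B$ to the Brownian motions alone. Let $\cS$ be the set of solutions of \eqref{ode} with $x=0$, and put
\[
D(t)=\operatorname{diam}\{y(t):y\in\cS\}.
\]
Limits as $\kappa\to0$ are taken along an arbitrary sequence. By the Arzel\`a--Ascoli theorem the paths $X^\kappa$ are a.s.\ relatively compact, with limit points in $\cS$. Hence
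\begin{equation}\label{funnel}
\limsup_{\kappa\to0}|X^\kappa_t-\tilde X^\kappa_t|\le D(t)\qquad\text{a.s.}
\end{equation}

\begin{thm}\label{thm1}
\emph{(a)} If $\alpha\ge1/2$, then almost surely $\cS$ consists of one path, and $X^\kappa$ converges to it locally uniformly.

\emph{(b)} If $\alpha<1/2$, then for every $T>0$
\begin{equation}\label{spont}
\lim_{\rho\to0}\ \limsup_{\kappa\to0}\ \PP\Big(\sup_{t\le T}|X^\kappa_t-\tilde X^\kappa_t|\le\rho\Big)=0 .
\end{equation}
Every limit point in distribution of the random measures $\operatorname{Law}(X^\kappa\,|\,b)$ on $C([0,T];\R^d)$ is almost surely atomless, and $\cS$ is almost surely uncountable.
\end{thm}

For $\alpha<1/2$ we set
\[
\gamma=\frac1{1-2\alpha},\qquad \nu=\min\Big\{2\gamma,\ \frac{2+\alpha d}{1-\alpha}\Big\}.
\]

\begin{thm}\label{thm2}
Let $\alpha<1/2$ and $\eta>0$.
\begin{itemize}
\item[(i)] Almost surely, $\displaystyle\lim_{t\to0}\frac{\log D(t)}{\log t}=\gamma$.
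\item[(ii)] $\displaystyle\lim_{t\to0}\liminf_{\kappa\to0}\PP\big(t^{\gamma+\eta}\le|X^\kappa_t-\tilde X^\kappa_t|\le t^{\gamma-\eta}\big)=1$.
\item[(iii)] For all sufficiently small $t>0$,
\[
t^{\nu+\eta}\le\liminf_{\kappa\to0}\EE|X^\kappa_t-\tilde X^\kappa_t|^2\le\limsup_{\kappa\to0}\EE|X^\kappa_t-\tilde X^\kappa_t|^2\le\EE D(t)^2\le t^{\nu-\eta}.
\]
\end{itemize}
\end{thm}

\begin{rem}
For $\alpha>1/2$, Theorem \ref{thm1}(a) also follows from \cite{CHR}. The condition $d\ge3$ is needed in (b): in the plane the stream function is conserved, and solutions of \eqref{ode} are unique until they reach a zero of $b$. For $\alpha<1/2$ we do not prove that the zero-noise limit is unique. The statements hold for all limit points.
\end{rem}

The proof has three steps.
\begin{itemize}
\item We describe the distance between two trajectories of a truncated field as a semimartingale, with estimates uniform in the truncation (Lemma \ref{key}).
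\item We deduce that trajectories from nearby points separate (Lemma \ref{sep}). A gradient bound for the Kolmogorov equation transfers this to solutions of \eqref{sde} from one point (Lemma \ref{comp}).
\item We control all solutions of \eqref{ode} by comparing them with finitely many trajectories of a truncated field (Lemma \ref{all}).
\end{itemize}

We first set up the local picture. Constants $c,C$ depend only on $d,\alpha$ and on exponents $p,\eta$ when these occur. A number is \emph{dyadic} if it equals $2^{-j}$ for an integer $j\ge0$. We put $\beta=\alpha/2$ and $x^\perp=x-x_1e_1$, and identify $e_1^\perp$ with $\R^{d-1}$.

Fix a smooth radial function $\phi\ge0$, $\phi\not\equiv0$, with compact support in the open unit ball. To a label $q=(i,j,\xi,\ell)$ with $1\le i<j\le d$, centre $\xi$ and size $\ell>0$ we attach the eddy
\[
h_q(x)=(e_i\partial_j\phi-e_j\partial_i\phi)\Big(\frac{x-\xi}{\ell}\Big).
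\]
Let $\mm$ be the product of counting measure in $(i,j)$ and $\ell^{-d-1}d\xi\,d\ell$. As recalled in Appendix \ref{frame}, we may assume that $b=\int\ell^\alpha h_q\,W(dq)$, where the eddies are periodised and $W$ is a white noise with intensity $\mm$. Let $b_L$ be the part of this integral with $\ell>L$, and let $\cG_L$ be generated by the corresponding part of $W$.

Fix a dyadic $L\le1/4$ and put
\[
v_L=b_L(0),\qquad \lambda=L^\alpha/|v_L| .
\]
We rotate the axes so that $v_L$ points along $e_1$, and measure length in units of $L$ and time in units of $L/|v_L|$. We call these the \emph{local units}. For $s\in[-1,1]$, and $\delta$ dyadic or zero, define
\begin{equation}\label{V}
V^s_\delta=e_1+\lambda g+\lambda\int\mathbf 1_{\{|\xi|\le10,\ \delta<\ell\le1,\ \xi_1-\ell\le s\}}\,\ell^\alpha h_q\,W'(dq),
\end{equation}
and put $V_\delta=V^1_\delta$ and $V=V_0$. Here $g$ is smooth, $\cG_L$-measurable and supported in $\{|x|\le2\}$, and $W'$ is a white noise with intensity $\mm$, independent of $\cG_L$. They are defined in Appendix \ref{frame} in such a way that, in local units, $b_{L\delta}$ and $b$ coincide on the unit ball with $V_\delta$ and $V$. Note that
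\[
V^s_\delta=V_\delta\ \text{ on }\{x_1\le s\},\qquad V^s_\delta=e_1\ \text{ on }\{x_1\ge3\}.
\]

By Lemma \ref{moments} there is a random variable $\Xi_L\ge1$, with all moments bounded uniformly in $L$, such that for all $s$ and all dyadic $\delta$
\begin{gather}
|V^s_\delta-e_1|\le\lambda\Xi_L,\qquad|\nabla^kV^s_\delta(x)|\le\lambda\Xi_L\big(\delta+(x_1-s)_+\big)^{\beta-k}\quad(k=1,2,3),\label{reg}\\
[V]_{C^\beta}\le\lambda\Xi_L,\qquad|V-V_\delta|\le\lambda\Xi_L\,\delta^\beta .\label{reg2}
\end{gather}
For a constant $\eps\le1/100$, to be fixed below, let
\[
G_L=\{\lambda\Xi_L\le\eps\}=\{\Xi_LL^\alpha\le\eps|v_L|\}.
\]
We write $P$ for the conditional probability given $\cG_L$. Under $P$ the quantities $\lambda$ and $g$ are deterministic. We may assume $\lambda\le1$, since otherwise $P(G_L)=0$. Let $(\cF_s)$ be the augmented filtration generated by $W'$ on $\{\xi_1-\ell\le s\}$. Given a dyadic $\delta$, let $\sigma$ be the infimum of those $s\in[-1,1]$ for which \eqref{reg} fails when $\lambda\Xi_L$ is replaced by $\eps$. This is a stopping time, and $\sigma=\infty$ on $G_L$.

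Call a deterministic continuous path $w:[0,\infty)\to\R^d$ \emph{admissible} if $w(0)=0$, $w$ is constant on $[1,\infty)$, and
\[
|w(t)-w(t')|\le\eps(\delta+|t-t'|)\qquad\text{for all }t,t'.
\]
For such a path and a point $x$ of the cylinder $\mathcal C=\{|x_1|\le1,\ |x^\perp|\le2\}$, let $Y^s$ solve
\[
Y^s(t)=x+\int_0^tV^s_\delta(Y^s(t'))\,dt'+w(t),
\]
and put $Y=Y^1$. For $s<\sigma$ and $t\ge t'$ we have
\begin{equation}\label{line}
|Y^s(t)-Y^s(t')-(t-t')e_1|\le2\eps(\delta+t-t').
\end{equation}
So for $x_1\le s<\sigma$ the path $Y^s$ first reaches the plane at level $s$ at a time $T(s)\le3$, and it agrees with $Y$ until then. We record the place and time of this crossing in
\[
\Gamma(s)=Y(T(s))-T(s)e_1 .
\]

Let $\tilde Y^s,\tilde T,\tilde\Gamma$ be the same objects for a second point $\tilde x\in\mathcal C$ and the \emph{same} path $w$. For $s\ge s_0:=\max(x_1,\tilde x_1)$ define
\[
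Z_s=\tilde\Gamma(s)-\Gamma(s),\qquad N_s=\tilde Y^s(8)-Y^s(8).
\]
Thus $Z^\perp_s$ is the difference of the crossing points and $Z_s\cdot e_1=T(s)-\tilde T(s)$, while $N_s$ is the separation predicted from the eddies revealed so far. Errors will be measured by
\[
\varrho_s=\delta+2\sup_{t\ge0}\big|w(t+|T(s)-\tilde T(s)|)-w(t)\big|,\qquad r_s=|Z^\perp_s|+\varrho_s/\eps,
\]
and by the function
\[
\omega(r)=\int_0^1\ell^{2\alpha-2}\min(\ell,r)\,d\ell\le
\begin{cases}Cr^{2\alpha},&\alpha<1/2,\\ Cr\log(e+1/r),&\alpha\ge1/2.\end{cases}
\]

The first step of the proof is the following lemma.

\begin{lemm}\label{key}
Under $P$, the process $(N_s)_{s_0\le s\le1}$ is a continuous semimartingale with drift $\lambda^2m_s\,ds$ and covariation $\lambda^2a_s\,ds$. For $s<\sigma$,
\begin{equation}\label{key1}
|N_s-Z_s|\le C\eps r_s,\qquad|m_s|\le C\eps\,\omega(r_s),\qquad|a_s|\le Cr_s\,\omega(r_s).
\end{equation}
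If $\alpha<1/2$, then the block $a_s^\perp$ of $a_s$ on $e_1^\perp$ satisfies, for $s<\sigma$,
\begin{equation}\label{key2}
|a^\perp_s-S(N_s^\perp)|\le C\eps r_s^{1+2\alpha}+Cr_s^2,
\end{equation}
where, with $\hat z=z/|z|$ and a constant $c_0>0$,
\begin{equation}\label{S}
S(z)=c_0|z|^{1+2\alpha}\Big(\hat z\otimes\hat z+\frac{d-1+2\alpha}{d-2}\,(I-\hat z\otimes\hat z)\Big),\qquad z\in\R^{d-1}.
\end{equation}
The constants do not depend on $\eps$.
\end{lemm}

The matrix \eqref{S} is the one that governs the pair motion in the incompressible Kraichnan model in dimension $d-1$.

\begin{proof}
The semimartingale property is It\^o's formula \eqref{ito}. To estimate the coefficients, fix $s<\sigma$ and write $V_*=V^s_\delta$, $z=Z^\perp_s$ and $r=r_s$.

\emph{The paths beyond the plane.} Restart the paths at their crossing times:
\[
y(t)=Y^s(T(s)+t),\qquad\tilde y(t)=\tilde Y^s(\tilde T(s)+t),\qquad0\le t\le5 .
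\]
Put $\bar y(t)=y(0)+te_1$. By \eqref{line}, both $|y-\bar y|$ and $|\tilde y-\bar y-z|$ are at most $2\eps(\delta+t)$. Every point $x'$ of the segment from $y(t)$ to $\tilde y(t)$ therefore has $\delta+(x_1'-s)_+\ge t/2$. On this segment we get
\begin{equation}\label{ahead}
|\nabla^kV_*|\le C\eps\,t^{\beta-k},\qquad k=1,2,3 .
\end{equation}
The forcing terms in the equations for $y$ and $\tilde y$ differ by at most $\varrho_s\le\eps r$. Since $t^{\beta-1}$ is integrable, Gronwall's inequality gives
\begin{equation}\label{par}
|\tilde y(t)-y(t)-z|\le C\eps r,\qquad0\le t\le5 .
\end{equation}
From $t=5$ on, both paths lie in $\{x_1\ge3\}$ and move with velocity $e_1$. Hence $N_s-Z_s=\tilde y(5)-y(5)-z$, which proves the first bound in \eqref{key1}.

\emph{The coefficients.} Let $h=h_q$ be an eddy revealed at level $s$, that is, $\xi_1=s+\ell$ with $\delta<\ell\le1$. It vanishes with all its derivatives on $\{x_1\le s\}$. So the first two variations of $Y^s$ in the direction $h$ vanish up to time $T(s)$. After the restart they solve
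\begin{align*}
\dot u_1&=J_1+h(y),& J_1&=\nabla V_*(y)u_1,\\
\dot u_2&=J_2+2\nabla h(y)u_1,& J_2&=\nabla V_*(y)u_2+\nabla^2V_*(y)[u_1,u_1],
\end{align*}
with $u_1(0)=u_2(0)=0$. We compare them with the solutions of
\[
\dot{\bar u}_1=h(\bar y),\qquad\dot{\bar u}_2=2\nabla h(\bar y)\bar u_1,\qquad\bar u_1(0)=\bar u_2(0)=0 .
\]
Within this proof, $\Delta F$ denotes the change in a quantity $F$ when $(y,\bar y)$ is replaced by $(\tilde y,\bar y+z)$. Formula \eqref{ito} reads
\begin{equation}\label{coef}
a_s=\int(\Delta u_1(5))^{\otimes2}\,\ell^{2\alpha}\,\mm_s(dq),\qquad m_s=\frac12\int\Delta u_2(5)\,\ell^{2\alpha}\,\mm_s(dq),
\end{equation}
where $\mm_s$ is counting measure in $(i,j)$ times $\ell^{-d-1}d\xi^\perp d\ell$ on $\{\delta<\ell\le1\}$.

We have $|\nabla^kh|\le C\ell^{-k}$. For $t\ge3\ell$ all four paths lie beyond the support of $h$, and for $t\le3\ell$ we have $|y-\bar y|\le8\eps\ell$. In particular $u_i$ and $\bar u_i$ vanish unless $|\xi^\perp-y(0)^\perp|\le2\ell$. Thus, for given $\ell$, only a set of centres $\xi^\perp$ of measure $C\ell^{d-1}$ contributes, and the restriction $|\xi|\le10$ in \eqref{V} plays no role. We claim that
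\begin{equation}\label{claim}
|\Delta(u_i-\bar u_i)|\le C\eps\min(\ell,r)\quad\text{on }[0,5],\qquad i=1,2 .
\end{equation}

\emph{Proof of \eqref{claim} for $\ell\le r$.} Gronwall's inequality and \eqref{ahead} give $|u_1|\le C\min(t,\ell)$, and then $|u_2|\le C\min(t,\ell)$. Consequently $|J_i|\le C\eps\ell\,t^{\beta-1}$. Also
\[
|\nabla^kh(y)-\nabla^kh(\bar y)|\le C\eps\ell^{-k}\mathbf 1_{\{t\le3\ell\}},\qquad k=0,1 .
\]
We use the identity
\begin{equation}\label{prod}
\nabla h(y)u_1-\nabla h(\bar y)\bar u_1=(\nabla h(y)-\nabla h(\bar y))u_1+\nabla h(\bar y)(u_1-\bar u_1).
\end{equation}
Integrating the equations, first for $i=1$ and then for $i=2$, we obtain
\begin{equation}\label{single}
|u_i-\bar u_i|\le C\eps\ell .
\end{equation}
These bounds hold for every $\ell$ and for both paths. They give \eqref{claim} when $\ell\le r$.

\emph{Proof of \eqref{claim} for $\ell>r$.} By \eqref{ahead} and \eqref{par}, $|\Delta\nabla^kV_*(y)|\le C\eps r\,t^{\beta-k-1}$ for $k=1,2$. Since $|u_i|\le Ct$, this gives
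\[
|\Delta J_1|\le C\eps t^{\beta-1}(r+|\Delta u_1|),\qquad|\Delta J_2|\le C\eps t^{\beta-1}(r+|\Delta u_1|+|\Delta u_2|).
\]
Moreover $|\Delta\nabla^kh(y)|+|\Delta\nabla^kh(\bar y)|\le Cr\ell^{-k-1}\mathbf 1_{\{t\le3\ell\}}$. Gronwall's inequality yields $|\Delta u_1|\le Cr$ and then $|\Delta u_2|\le Cr$. Hence $\int_0^5|\Delta J_i|\,dt\le C\eps r$. For $k=0,1$ and $t\le3\ell$,
\[
\big|\Delta\big(\nabla^kh(y)-\nabla^kh(\bar y)\big)\big|\le C\ell^{-k-1}|\tilde y-y-z|+C\ell^{-k-2}|z|\,|y-\bar y|\le C\eps r\ell^{-k-1},
\]
and the left side vanishes for $t>3\ell$. The case $k=0$ proves \eqref{claim} for $i=1$. Now apply $\Delta$ to the right side of \eqref{prod}. By the case $k=1$, by \eqref{single} and by \eqref{claim} for $i=1$, each of the four resulting products is at most $C\eps r\ell^{-1}\mathbf 1_{\{t\le3\ell\}}$. This proves \eqref{claim} for $i=2$.

\emph{Conclusion.} For fixed $i,j,\ell$, the vector $\bar u_2(5)$ is a function of $y(0)^\perp-\xi^\perp$. Hence $\int\Delta\bar u_2(5)\,d\xi^\perp=0$, and \eqref{coef} and \eqref{claim} give $|m_s|\le C\eps\,\omega(r)$. Since $|\Delta\bar u_1|\le C\min(\ell,r)$, they also give $|a_s|\le Cr\omega(r)$ and
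\[
\Big|a_s-\int(\Delta\bar u_1(5))^{\otimes2}\,\ell^{2\alpha}\,\mm_s(dq)\Big|\le C\eps r\omega(r).
\]
Let $\alpha<1/2$. The vector $\bar u_1(5)$ is the integral of $h$ over the whole line $y(0)+\R e_1$. If we extend the last integral, so interpreted, to all $\ell>0$, then its block on $e_1^\perp$ becomes $S(z)$ by Lemma \ref{kraich}. The sizes $\ell\le\delta$ contribute at most $C\delta^{1+2\alpha}\le C\eps r^{1+2\alpha}$, and the sizes $\ell>1$ at most $Cr^2$. Finally $|S(z)-S(N_s^\perp)|\le Cr^{2\alpha}|z-N^\perp_s|\le C\eps r^{1+2\alpha}$. This proves \eqref{key2}.
\end{proof}

We now fix $\eps$. We require $C\eps\le1/2$ in the first bound of \eqref{key1}. With $n_s=|N^\perp_s|$ this gives
\begin{equation}\label{rn}
\tfrac12n_s\le r_s\le2n_s+2\varrho_s/\eps\qquad(s<\sigma).
\end{equation}
Let $\alpha<1/2$. From \eqref{S},
\[
\operatorname{Tr}\big(S(z)\nabla^2|z|^p\big)=c_0\,p\,(p+d+2\alpha-2)\,|z|^{p+2\alpha-1}.
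\]
Take $p=-1$ or $p=1-2\alpha$. As long as $s<\sigma$ and $\varrho_s/\eps\le n_s\le\eps^\gamma$, Lemma \ref{key} shows that the drift of $n_s^p$ is
\begin{equation}\label{drift}
\lambda^2n_s^{p+2\alpha-1}\Big(\frac{c_0}2\,p\,(p+d+2\alpha-2)+O(\eps)\Big).
\end{equation}
Since $d\ge3$, the main term is negative for $p=-1$ and positive for $p=1-2\alpha$. We take $\eps$ so small that in both cases the error is at most half the size of the main term. From now on constants may depend on $\eps$.

\begin{cor}\label{exit}
Let $\alpha<1/2$, and let $s'\ge s_0$ be a stopping time. Let $s''\le1$ and $r_->0$ be numbers such that $\varrho_s\le\eps r_-$ whenever $s\le s''$ and $s<\sigma$. Then on $\{s'\le s''\}$
\begin{equation}\label{E1}
P\Big(\sigma=\infty,\ \inf_{s'\le s\le s''}n_s\le r_-\,\Big|\,\cF_{s'}\Big)\le r_-\big(n_{s'}^{-1}+C\big).
\end{equation}
If $r_+\le\eps^\gamma$ and $h>0$, then on $\{s'+h\le s''\}$
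\begin{equation}\label{E2}
P\big(\sigma=\infty,\ r_-<n_s<r_+\text{ for all }s\in[s',s'+h]\,\big|\,\cF_{s'}\big)\le\frac{Cr_+^{1-2\alpha}}{\lambda^2h}.
\end{equation}
\end{cor}

\begin{proof}
While $n_s\ge r_-$, the drift of $n_s^{-1}$ is negative if $n_s\le\eps^\gamma$, by \eqref{drift}. Otherwise it is at most $C$, by \eqref{key1} and \eqref{rn}. While $r_-<n_s<r_+$, the drift of $n_s^{1-2\alpha}$ is at least $c\lambda^2$. Both bounds follow by optional stopping.
\end{proof}

We come to the second step.

\begin{lemm}\label{sep}
Let $\alpha<1/2$ and let $\zeta\ne\tilde\zeta$ be points of $\R^d$. Along a sequence $\varsigma\to0$, let $x=\varsigma\zeta$ and $\tilde x=\varsigma\tilde\zeta$, let $\delta=o(\varsigma)$ be dyadic, and let $w$ be admissible with $[w]_{C^{1/3}}=O(\varsigma\log(1/\varsigma))$. Then for $0<\tau\le1/2$ and $R>0$,
\[
\limsup_{\varsigma\to0}P\Big(G_L,\ \inf_{\tau\le t\le1/2}|\tilde Y(t)-Y(t)|\le R\Big)\le C\Big(\frac R{(\lambda^2\tau)^\gamma}\Big)^{1/2-\alpha}.
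\]
\end{lemm}

\begin{proof}
Put $\Lambda=(\lambda^2\tau)^\gamma\le1$. We may assume that $R/\Lambda$ is below a small constant. By \eqref{line}, the crossing times of level $s<\sigma$ are at most $2|s|+O(\varsigma)$. Let $s_1=\varsigma^{(1-2\alpha)/4}$. Then there are deterministic numbers $\varrho'=o(\varsigma)$ and $\varrho''=O(\varsigma\log(1/\varsigma))$ such that, before $\sigma$,
\[
\varrho_s\le\varrho'\ \text{ for }s\le s_1,\qquad\varrho_s\le\varrho''\ \text{ for }s\le1 .
\]

On $\{\sigma>s_0\}$ the crossing times of level $s_0$ are $O(\varsigma)$. Hence \eqref{reg2} and the bound on $w$ give
\[
Z_{s_0}^\perp=\varsigma(\tilde\zeta-\zeta)+\big(\tilde T(s_0)-T(s_0)\big)V(0)+o(\varsigma)\qquad\text{a.s.}
\]
The vector $V(0)$ has a non-degenerate Gaussian law, so it is a.s.\ not parallel to $\tilde\zeta-\zeta$. By \eqref{rn}, the ratio $n_{s_0}/\varsigma$ is a.s.\ eventually bounded above and away from zero on $\{\sigma>s_0\}$.

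We follow $n_s$ through three stages. All probabilities refer to intersections with $\{\sigma=\infty\}$.

First apply Corollary \ref{exit} on $[s_0,s_1]$ with $r_-=\varrho'/\eps$ and $r_+=\varsigma^{1/2}$. Both right-hand sides tend to zero. So, outside an event of probability $o(1)$, the process reaches $\varsigma^{1/2}$ before level $s_1$.

Restart at that level with $r_-=\varrho''/\eps$, $r_+=(R\Lambda)^{1/2}$ and $h=\tau/4$. The process reaches $(R\Lambda)^{1/2}$ before level $\tau/2$, outside an event of probability $C(R/\Lambda)^{1/2-\alpha}+o(1)$.

Finally, let $C_1$ be a constant. By \eqref{E1}, the probability that the process afterwards falls to $C_1R$ before level $1$ is at most $CC_1(R/\Lambda)^{1/2}$ for small $\varsigma$.

It remains to pass from levels to times. Suppose that $\sigma=\infty$ and that $|\tilde Y(t)-Y(t)|\le R$ for some $t\in[\tau,1/2]$. Let $s=Y(t)\cdot e_1$. For small $\varsigma$, \eqref{line} shows that $s\in[\tau/2,1]$, that $|T(s)-t|+|\tilde T(s)-t|\le C(R+\delta)$, and hence that $|Z^\perp_s|\le C(R+\delta)$. By \eqref{rn}, $n_s\le C_1R$ for a suitable constant $C_1$. The three stages bound the probability of this event.
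\end{proof}

We return to the original units. Let $a=2/(2+\beta)$, so that $1/2<a<1<a(1+\beta)$. For small $\kappa$ put $\varsigma_\kappa=\sqrt\kappa/\log(1/\kappa)$, and let $\delta_\kappa$ be the dyadic number in $[\kappa^a,2\kappa^a)$. Let $\zeta,\tilde\zeta$ be standard Gaussian vectors, independent of each other and of everything else. Denote by $\hat X^\kappa$ and $\check X^\kappa$ the solutions of \eqref{sde} with drift $b_{\delta_\kappa}$, \emph{both driven by $B$}, starting from $\varsigma_\kappa\zeta$ and $\varsigma_\kappa\tilde\zeta$.

\begin{lemm}\label{comp}
For $t,R>0$ and every event $G$ determined by $W$,
\[
\limsup_{\kappa\to0}\PP\big(G,\ |X^\kappa_t-\tilde X^\kappa_t|\le R\big)\le e\,\limsup_{\kappa\to0}\EE\Big[\mathbf 1_G\exp\big(-|\hat X^\kappa_t-\check X^\kappa_t|^2/R^2\big)\Big].
\]
\end{lemm}

\begin{proof}
Fix $k\in\R^d$ and write $\delta=\delta_\kappa$. Let $\theta_t(x)=E_B\exp(ik\cdot X^{\kappa,x}_t)$, and let $\theta^\delta$ be the same function for the drift $b_\delta$. As $b$ is H\"older continuous, $\theta$ is a classical solution of $\partial_t\theta=\kappa\Delta\theta+b\cdot\nabla\theta$, and likewise for $\theta^\delta$. Both functions are $e^{ik\cdot x}$ times a periodic function, so energy estimates in the norm $\|\cdot\|$ of $L^2$ over one period have no boundary terms. In particular
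\begin{equation}\label{grad}
2\kappa\int_0^\infty\|\nabla\theta^\delta_{t'}\|^2\,dt'\le1 .
\end{equation}

By Lemma \ref{moments}, $(b-b_\delta)\cdot\nabla\theta^\delta=\operatorname{div}(A_\delta\nabla\theta^\delta)$, where $\|A_\delta\|_\infty=O(\delta^{1+\beta})$ a.s. Test the equation for $\theta-\theta^\delta$ against this difference and use \eqref{grad}. This gives
\[
\|\theta_t-\theta^\delta_t\|^2\le\frac{\|A_\delta\|_\infty^2}{2\kappa}\int_0^t\|\nabla\theta^\delta_{t'}\|^2dt'\le\frac{\|A_\delta\|^2_\infty}{4\kappa^2}\longrightarrow0\qquad\text{a.s.}
\]
Next let $h=1/\log(1/\kappa)$. By \eqref{grad} there is $t'\in[t,t+h]$ with $\|\nabla\theta^\delta_{t'}\|\le(2\kappa h)^{-1/2}$. Also $|\theta^\delta_{t'}-\theta^\delta_t|\le|k|(h\|b_\delta\|_\infty+\sqrt{2d\kappa h})\to0$. Therefore
\[
\|\theta^\delta_t(\cdot+\varsigma_\kappa\zeta)-\theta^\delta_t\|\le\varsigma_\kappa|\zeta|(2\kappa h)^{-1/2}+o(1)\longrightarrow0\qquad\text{a.s.}
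\]
The law of $|\theta_t(x)-\theta^\delta_t(x+\varsigma_\kappa\zeta)|$ does not depend on $x$. By bounded convergence we conclude that $\EE|\theta_t(0)-\theta^\delta_t(\varsigma_\kappa\zeta)|^2\to0$.

Let $E_\zeta$ denote the expectation in $\zeta$ and $\tilde\zeta$. Up to an error that tends to zero in $L^1(\PP)$, the quantity $E_Be^{ik\cdot(X^\kappa_t-\tilde X^\kappa_t)}=|\theta_t(0)|^2$ equals
\[
\big|E_BE_\zeta e^{ik\cdot\hat X^\kappa_t}\big|^2\le E_B\big|E_\zeta e^{ik\cdot\hat X^\kappa_t}\big|^2=E_BE_\zeta e^{ik\cdot(\hat X^\kappa_t-\check X^\kappa_t)} .
\]
Multiply by $\mathbf 1_G$, take expectations, and integrate $k$ against the centred Gaussian law with covariance $2R^{-2}I$. The lemma follows because $\mathbf 1_{\{|z|\le R\}}\le e^{1-|z|^2/R^2}$.
\end{proof}

A time $t$ corresponds to the local time $\tau=t|v_L|/L$, and
\begin{equation}\label{units}
\lambda^2\tau=L^{2\alpha-1}t/|v_L|,\qquad L(\lambda^2\tau)^\gamma=(t/|v_L|)^\gamma .
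\end{equation}

\begin{cor}\label{lower}
Let $\alpha<1/2$, $u>0$, $R>0$ and $0<t\le L/(2u)$. Let $A\in\cG_L$ be contained in $\{|v_L|\le u\}$. Then both
\[
\limsup_{\kappa\to0}\PP\big(A\cap G_L,\ |X^\kappa_t-\tilde X^\kappa_t|\le R\big)\quad\text{and}\quad\PP\Big(A\cap G_L,\ \inf_{t\le t'\le L/(2u)}D(t')<R\Big)
\]
are at most $C\big(R\,(u/t)^\gamma\big)^{1/2-\alpha}\,\PP(A)$.
\end{cor}

\begin{proof}
Condition on $\cG_L,B,\zeta,\tilde\zeta$ and pass to local units. Let $w$ be the rescaled path $\sqrt{2\kappa}B$, stopped at local time $1$. Choose $\vartheta<1/2$ with $a(1-\vartheta)<1/2$. The path $B$ is locally $\vartheta$-H\"older, we have $h^\vartheta\le\delta^{\vartheta-1}(\delta+h)$ for all $h,\delta>0$, and $\sqrt\kappa\,\delta_\kappa^{\vartheta-1}\to0$. Hence $w$ is admissible for small $\kappa$. The other hypotheses of Lemma \ref{sep} hold by the choice of $\varsigma_\kappa$ and $\delta_\kappa$. On $G_L$ the paths stay in the unit ball up to local time $1/2$, so that they coincide there with $Y$ and $\tilde Y$. Lemma \ref{sep}, \eqref{units} and Fatou's lemma give
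\[
\limsup_{\kappa\to0}\PP\Big(A\cap G_L,\ \inf_{t\le t'\le L/(2u)}|\hat X^\kappa_{t'}-\check X^\kappa_{t'}|\le R\Big)\le C\big(R\,(u/t)^\gamma\big)^{1/2-\alpha}\,\PP(A).
\]
The first assertion follows from Lemma \ref{comp} and the identity $e^{-|z|^2/R^2}=\int_0^\infty e^{-\rho}\mathbf 1_{\{|z|\le R\sqrt\rho\}}\,d\rho$. The limit points of $\hat X^\kappa$ and $\check X^\kappa$ lie in $\cS$, so \eqref{funnel} holds for these paths too, at all times. Fatou's lemma then gives the second assertion.
\end{proof}

The third step concerns upper bounds. We work again in local units, now with $w=0$ and any $\alpha\in(0,1)$.

\begin{lemm}\label{two}
Let $s_0\le s\le s+h\le1$, $R\ge\delta$, $Q\ge1$ and $p\ge2$. Then
\[
P\Big(G_L,\ \sup_{s\le s'\le s+h}|Z_{s'}-Z_s|>Q\big(|Z_s^\perp|+R\big)\Big)\le C_pQ^{-p}\exp\big(C_p\lambda^2h\,\omega(R)/R\big).
\]
\end{lemm}

\begin{proof}
On $\{\sigma>s\}$ let $\rho_{s'}=\big((|Z^\perp_s|+R)^2+|N_{s'}-N_s|^2\big)^{1/2}$. For $s\le s'<\sigma$, \eqref{key1} and \eqref{rn} give $r_{s'}\le C\rho_{s'}$ and $|Z_{s'}-Z_s|\le C\rho_{s'}$. As $\omega$ increases and $\omega(r)/r$ decreases, $\omega(r_{s'})\le C\rho_{s'}\omega(R)/R$. By \eqref{key1} and It\^o's formula, the process
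\[
\rho_{s'}^p\exp\big(-C_p\lambda^2(s'-s)\,\omega(R)/R\big),
\]
stopped at $\sigma$, is a nonnegative supermartingale. The claim follows from the maximal inequality, applied conditionally on $\cF_s$.
\end{proof}

A solution of $\dot y=V(y)$ need not be adapted to $(\cF_s)$. We compare it with a chain of trajectories that are, in the spirit of the proofs of path-by-path uniqueness in \cite{Da,Sh}.

\begin{lemm}\label{all}
\emph{(a)} Let $\alpha<1/2$, $0<\tau\le1/2$, $\mu=\lambda^2\tau$ and $\eta,p>0$. On $G_L$, outside an event of $P$-probability at most $C\mu^p$, any two solutions of $\dot y=V(y)$, $y(0)=0$, stay within distance $C\mu^{\gamma-\eta}$ of each other on $[0,\tau]$.

\emph{(b)} Let $\alpha\ge1/2$. There is $\lambda_0>0$ such that, if $\lambda\le\lambda_0$, then $P$-a.s.\ on $G_L$ any two solutions of $\dot y=V(y)$ with a common initial point in $\{|x|\le1/4\}$ agree on $[0,1/8]$.
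\end{lemm}

\begin{proof}
We work on $G_L$, with levels in an interval $I=[\bar s,\bar s+h_0]\subset[-1,1]$, where $h_0$ is dyadic and $\bar s\in\{0,-1/2\}$. Let $m\ge2$ be a power of two, and let $K\ge1$ be an integer. Put
\[
h_k=h_0m^{-k},\qquad R_k=R_0m^{-k},\qquad\delta=h_K^2,
\]
where $R_0$ will be chosen so that $R_K\ge h_K^{1+\beta}$. The \emph{reference paths} are the solutions of $\dot Y=V_\delta(Y)$ starting from the points of $\mathcal C\cap\delta\Z^d$. Let $H$ be the event that
\begin{equation}\label{H}
\sup_{s'\in[s,s+h_k]\cap I}|Z_{s'}-Z_s|\le Q\big(|Z^\perp_s|+R_k\big)
\end{equation}
for all $k<K$, all $s\in I\cap\delta\Z$, and all pairs of reference paths starting at levels at most $s$. Lemma \ref{two} gives, for every $p'\ge2$,
\begin{equation}\label{PH}
P(G_L\setminus H)\le C_{p'}K\delta^{-2d-1}Q^{-p'}\max_{k<K}\exp\big(C_{p'}\lambda^2h_k\,\omega(R_k)/R_k\big).
\end{equation}

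Assume that $H$ occurs. Let $y$ be any solution of $\dot y=V(y)$ that crosses level $\bar s$ at a point with $|y^\perp|\le1$, and let $\Gamma$ be its crossing function. For $s\in I\cap\delta\Z$, take a reference path starting at level $s$ within distance $C\delta$ of the crossing point of $y$. Shift its time so that it starts when $y$ crosses, and let $\Gamma^s$ be its crossing function. A time shift adds a constant multiple of $e_1$ to a crossing function, so it does not affect \eqref{H}. Define
\[
E_k=\max_s\ \sup_{[s,s+h_k]}|\Gamma-\Gamma^s|,
\]
where the maximum is over $s\in\bar s+h_k\Z$ with $[s,s+h_k]\subset I$.

The derivative of $\Gamma$ is $(V-e_1)/(V\cdot e_1)$ at the crossing point, and the same holds for $\Gamma^s$ with $V_\delta$. On $[s,s+h_K]$ the two crossing points are within distance $Ch_K$. So \eqref{reg2} gives
\[
E_K\le C\delta+Ch_K^{1+\beta}\le CR_K .
\]
Now divide $[s,s+h_k]$ at the levels $s^{(j)}=s+jh_{k+1}$. On $[s^{(i)},s^{(i+1)}]$ we have
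\[
|\Gamma-\Gamma^s|\le E_{k+1}+\sum_{j=1}^i\big|\Gamma^{s^{(j)}}-\Gamma^{s^{(j-1)}}\big| .
\]
The $j$th difference is at most $E_{k+1}+C\delta$ at level $s^{(j)}$, and \eqref{H} controls it afterwards. Hence $E_k\le CQm(E_{k+1}+R_k)$, that is, $E_k/R_k\le CQ(E_{k+1}/R_{k+1}+m)$. By iteration,
\begin{equation}\label{E0}
E_0\le C_KQ^Km\,R_0 .
\end{equation}
Two solutions that cross level $\bar s$ at the same place and time can be compared with the same $\Gamma^{\bar s}$. Their crossing functions thus differ on $I$ by at most twice the right side of \eqref{E0}. Since $|V|\le2$, a constant multiple of this bounds their distance at equal times, as long as one of them is at a level in $I$.

(a) Take $\bar s=0$, $h_0\in[2\tau,4\tau)$, $R_0=(\lambda^2h_0)^\gamma$ and $m\in[\mu^{-\eta/2},2\mu^{-\eta/2})$. Fix $K\ge2\gamma/(\beta\eta)$ and let $Q=\mu^{-\eta/(2K)}$. Then $h_K^\beta\le\mu^\gamma\le R_0$, so $R_K\ge h_K^{1+\beta}$. Also
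\[
\lambda^2h_k\,\omega(R_k)/R_k\le C\lambda^2h_kR_k^{-1/\gamma}\le C .
\]
Since $1/\delta$ is bounded by a fixed power of $1/\mu$, the right side of \eqref{PH} is at most $C\mu^p$ for large $p'$. The right side of \eqref{E0} is at most $C\mu^{\gamma-\eta}$.

(b) Take $I=[-1/2,1/2]$, $K=1$, $R_0=m^{-\beta}$ and $Q=m^{\beta/2}$. Here we impose \eqref{H} with the smaller number $R_1=m^{-1-\beta}\ge\delta$ in place of $R_0$. The argument above then gives
\[
E_0\le CQm(E_1+R_1)\le Cm^{-\beta/2},\qquad P(G_L\setminus H)\le C_{p'}\,m^{4d+2-p'\beta/2+C_{p'}\lambda^2}.
\]
Choose $p'$ large and then $\lambda_0$ small, so that the last exponent is negative, and let $m\to\infty$. It follows that, a.s.\ on $G_L$, the solutions considered above are determined on $I$ by their crossing of level $-1/2$. Two solutions from a common point of $\{|x|\le1/4\}$ have a common backward extension to that level, by Peano's theorem. This proves (b).
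\end{proof}

In the original units, Lemma \ref{all}(a) and \eqref{units} say the following. Let $\mu=L^{2\alpha-1}t/|v_L|$. On $G_L\cap\{2t|v_L|\le L\}$, outside an event of conditional probability $C\mu^p$ given $\cG_L$,
\begin{equation}\label{upper}
\sup_{t'\le t}D(t')\le C\mu^{-\eta}\,(t/|v_L|)^\gamma .
\end{equation}

We can now prove the two theorems. We use that $v_L$ and $b(0)$ are centred Gaussian vectors whose covariances are bounded above and below, uniformly in $L\le1/4$.

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $\eta\in(0,\alpha/4)$ and let $t$ be small. It suffices to prove the statements with $O(\eta)$ in place of $\eta$, where the implied constant depends only on $d$ and $\alpha$.

\emph{Parts (i) and (ii).} Let $L\in[\sqrt t,2\sqrt t)$ be dyadic, and let $A=\{t^\eta\le|v_L|\le t^{-\eta}\}$. The moment bounds on $\Xi_L$ give $\PP(A\cap G_L)\ge1-Ct^\eta$. On $A$ we have $ct^2\le\mu\le Ct^{1/2}$. By \eqref{upper},
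\[
\PP\Big(\sup_{t'\le t}D(t')>Ct^{\gamma-(\gamma+2)\eta}\Big)\le Ct^\eta .
\]
Corollary \ref{lower} with $u=t^{-\eta}$ and $R=t^{\gamma+(\gamma+1)\eta}$ gives
\[
\PP\Big(\inf_{t\le t'\le2t}D(t')<R\Big)+\limsup_{\kappa\to0}\PP\big(|X^\kappa_t-\tilde X^\kappa_t|\le R\big)\le Ct^{(1/2-\alpha)\eta}.
\]
The Borel--Cantelli lemma along dyadic $t$ proves (i). Together with \eqref{funnel}, the same bounds prove (ii).

\emph{Lower bound in (iii).} Let $u_*=t^{\alpha/(1-\alpha)}$. If $L$ is comparable to $ut$, then $L^\alpha/u$ is comparable to $(u_*/u)^{1-\alpha}$. Note also that $(t/u_*)^\gamma=tu_*=t^{1/(1-\alpha)}$.

Take $u=1$ or $u=u_*t^{-\eta}$. Let $L\in[2ut,4ut)$ be dyadic and let $A=\{u/2\le|v_L|\le u\}$. Then $\PP(A)\ge cu^d$. On $A$ we have $\lambda\le Ct^{\eta/2}$, so $\PP(A\setminus G_L)=O(t^p)$ for every $p$. Corollary \ref{lower} with $R=c(t/u)^\gamma$, for a small constant $c$, gives
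\[
\liminf_{\kappa\to0}\EE|X^\kappa_t-\tilde X^\kappa_t|^2\ge c\,(t/u)^{2\gamma}u^d .
\]
The two choices of $u$ yield $t^{2\gamma}$ and $t^{(2+\alpha d)/(1-\alpha)+O(\eta)}$, up to constants.

\emph{Upper bound in (iii).} The inequality involving $\EE D(t)^2$ follows from \eqref{funnel} and Fatou's lemma, since $|X^\kappa_t|\le t\|b\|_\infty+\sqrt{2\kappa}|B_t|$. As $D(t)\le2t\|b\|_\infty$, we may discard events whose probability is $O(t^p)$ for every $p$. In particular we may assume $\|b\|_{C^{\alpha-\eta}}\le t^{-\eta}$.

Suppose first that $|b(0)|\le u_*t^{-\eta}$. For $y\in\cS$, the number $M=\sup_{t'\le t}|y(t')|$ satisfies $M\le t|b(0)|+t^{1-\eta}M^{\alpha-\eta}$. Hence $D(t)\le Ct^{1/(1-\alpha)-O(\eta)}$. This event has probability at most $C(u_*t^{-\eta})^d$, so it contributes at most $t^{\nu-O(\eta)}$ to $\EE D(t)^2$.

The remaining case is covered by $O(\log(1/t))$ events $\{u\le|b(0)|<2u\}$ with $u_*t^{-\eta}\le u\le t^{-\eta}$. For each of them take $L\in[8ut,16ut)$ dyadic. We may assume $\Xi_L\le t^{-\eta/4}$. By \eqref{reg},
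\[
|b(0)-v_L|\le\Xi_LL^\alpha\le Ct^{\eta/4}u .
\]
So $G_L$ occurs, $u/2\le|v_L|\le4u$, and $ct^2\le\mu\le Ct^\eta$. By \eqref{upper}, this event contributes at most $t^{-O(\eta)}(t/u)^{2\gamma}\min(u^d,1)$. The function $u^{-2\gamma}\min(u^d,1)$ on $[u_*,\infty)$ is largest at $u_*$ or at $1$. Hence each contribution is at most $t^{\nu-O(\eta)}$.
\end{proof}

In the next proof and in Section \ref{appl} we use the following observation. Fix $b$ and start \eqref{sde} from the uniform distribution on $\T^d$. Since $b$ is divergence free, this distribution is invariant. The laws of the paths are tight as $\kappa\to0$. Every limit point $\Pi$ is concentrated on integral curves of $b$ and has uniform one-time marginals.

\begin{proof}[Proof of Theorem \ref{thm1}]
(b) Theorem \ref{thm2}(ii) implies \eqref{spont}. The pairs $(b,\operatorname{Law}(X^\kappa\,|\,b))$ are tight. Let $(b,\mathsf P)$ be a limit point in distribution. By the portmanteau theorem and \eqref{spont}, the expected $\mathsf P\otimes\mathsf P$-measure of the diagonal is zero. So $\mathsf P$ is a.s.\ atomless. It is concentrated on the solutions of \eqref{ode}, which are therefore uncountably many.

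(a) For each dyadic $L\le1/4$, cover $\T^d$ by $CL^{-d}$ balls of radius $L/4$. Apply Lemma \ref{all}(b) at each centre $x_0$, and let $\Xi_L(x_0)$ be the corresponding copy of $\Xi_L$. By the moment bounds and the Borel--Cantelli lemma, $L^\alpha\max_{x_0}\Xi_L(x_0)\to0$ a.s. Also $b_L\to b$ uniformly. Hence every point where $b\ne0$ lies, for small $L$, in a ball to which the lemma applies. Thus, almost surely, \eqref{ode} has locally unique forward solutions from every such point.

It remains to avoid the zeros of $b$, which we do by the usual volume argument (cf.\ \cite{CHR}). The set $\mathcal Z_r=\{|b|\le r^{2/5}\}\subset\T^d$ has expected measure at most $Cr^{6/5}$. By Fatou's lemma, $\liminf_{r\to0}|\mathcal Z_r|/r=0$ a.s. Since $b$ is H\"older continuous of order $9/20$, an integral curve that meets a zero of $b$ then stays in $\mathcal Z_r$ for a time at least $r$, provided $r$ is small. So the $\Pi$-measure of the curves that meet a zero before time $T$ is at most $(T+1)|\mathcal Z_r|/r$ for all small $r$, and hence vanishes.

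For almost every $x$, equation \eqref{ode} thus has a solution that never meets a zero. By local uniqueness it is the only solution. Fubini's theorem and stationarity give almost sure uniqueness for $x=0$. The convergence of $X^\kappa$ follows by compactness.
\end{proof}

\section{Applications}\label{appl}

\subsection{Anomalous dissipation in the Kolmogorov equation}

For real $f\in L^2(\T^d)$, the function $\theta^\kappa_t(x)=E_Bf(X^{\kappa,x}_t)$ solves
\[
\partial_t\theta^\kappa=\kappa\Delta\theta^\kappa+b\cdot\nabla\theta^\kappa,\qquad\theta^\kappa_0=f .
\]
Write $\Sigma^{\kappa,x}_t=X^{\kappa,x}_t-\tilde X^{\kappa,x}_t$. The energy identity and the invariance of Lebesgue measure give the fluctuation--dissipation relation (see \cite{DE})
\begin{equation}\label{fdr}
\cD_\kappa(f,t):=2\kappa\int_0^t\|\nabla\theta^\kappa_s\|^2ds=\|f\|^2-\|\theta^\kappa_t\|^2=\frac12\int_{\T^d}E_B\big|f(X^{\kappa,x}_t)-f(\tilde X^{\kappa,x}_t)\big|^2dx .
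\end{equation}

\begin{thm}[Anomalous dissipation]\label{thm3}
\emph{(a)} If $\alpha\ge1/2$, then almost surely $\cD_\kappa(f,t)\to0$ as $\kappa\to0$, for all $f\in L^2(\T^d)$ and $t>0$.

\emph{(b)} If $\alpha<1/2$, then for every non-constant $f\in L^2(\T^d)$ and every $t>0$,
\[
\liminf_{\kappa\to0}\EE\cD_\kappa(f,t)>0 .
\]
If moreover $f\in H^1(\T^d)$, then the lower and the upper limit are both $t^{\nu+o(1)}$ as $t\to0$.

\emph{(c)} Let $\alpha<1/2$, and let $f$ be real analytic and not constant along any direction, for instance $f(x)=\sum_i\cos x_i$. Then for every $t>0$,
\[
\lim_{\rho\to0}\limsup_{\kappa\to0}\PP\big(\cD_\kappa(f,t)\le\rho\big)=0 .
\]
In particular, along any given sequence $\kappa\to0$ we have $\limsup\cD_\kappa(f,t)>0$ almost surely.
\end{thm}

\begin{proof}
(a) Almost surely, \eqref{ode} has a unique solution for almost every $x$. So the last expression in \eqref{fdr} tends to zero for continuous $f$. The general case follows by density, since $\cD_\kappa(\cdot,t)$ is a nonnegative quadratic form bounded by $\|\cdot\|^2$.

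(b) By stationarity, the solutions with initial data $e^{ik\cdot x}$, $k\in\Z^d$, are orthogonal in $L^2(\PP\otimes dx)$. With $\Sigma=\Sigma^{\kappa,0}_t$ this gives
\[
\EE\cD_\kappa(f,t)=\sum_k|\hat f(k)|^2\,\EE[1-\cos(k\cdot\Sigma)]\le\tfrac12\|\nabla f\|^2\,\EE|\Sigma|^2 .
\]
Choose $k\ne0$ with $\hat f(k)\ne0$. The law of $\Sigma$ is invariant under signed permutations of the coordinates. Hence, for every $p>0$,
\[
\EE[1-\cos(k\cdot\Sigma)]\ge\frac{|k|^2}{3d}\,\EE\big[|\Sigma|^2\mathbf 1_{\{|k||\Sigma|\le1\}}\big]\ge\frac{|k|^2}{3d}\big(\EE|\Sigma|^2-|k|^p\,\EE|\Sigma|^{p+2}\big).
\]
Also $\limsup_\kappa\EE|\Sigma|^{p+2}\le Ct^{p+2}$. Theorem \ref{thm2}(iii) now gives both assertions for small $t$. The first one extends to all $t$ because $\cD_\kappa(f,t)$ increases with $t$.

(c) Let $F_\kappa(z)=\cD_\kappa(f(\cdot+z),t)\ge0$ for $z\in\T^d$. Expanding $f$ in a Fourier series, we see that $F_\kappa$ extends holomorphically to a fixed complex neighbourhood of $\T^d$, with a bound depending only on $f$. For $t'\le t$, \eqref{fdr} gives
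\[
\int_{\T^d}F_\kappa\,dz\ge\frac12\int_{\T^d}E_B\big\|f(\cdot+\Sigma^{\kappa,x}_{t'})-f\big\|^2dx .
\]
By assumption, $\|f(\cdot+z)-f\|\ge c_f|z|$ for small $z$. Let $\eta>0$. Theorem \ref{thm2}(ii) at a small time $t'$ and Markov's inequality provide $c'>0$ such that $\PP(\int F_\kappa\ge c')\ge1-\eta$ for all small $\kappa$.

The nonnegative functions with the above holomorphic bound and with integral at least $c'$ form a compact subset of $C(\T^d)$. Each of them vanishes only on a null set. So the measure of $\{F\le\rho\}$ tends to zero with $\rho$, uniformly over this set. By stationarity, $\PP(\cD_\kappa(f,t)\le\rho)=\EE|\{F_\kappa\le\rho\}|$, and the first claim follows. The last one follows from Fatou's lemma.
\end{proof}

\subsection{The continuity equation}

\begin{cor}
Consider the equation $\partial_tu+\operatorname{div}(bu)=0$ on $[0,T]\times\T^d$. If $\alpha\ge1/2$, then almost surely every bounded initial datum has exactly one bounded weak solution. If $\alpha<1/2$, then almost surely every bounded initial datum has infinitely many.
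\end{cor}

\begin{proof}
Let $\Pi$ be as in Section \ref{main}, and let $F$ be a bounded measurable function of the path. The image of $F\Pi$ under $y\mapsto y(t)$ has a bounded density $u_t$, and $u$ is a weak solution. The choice $F(y)=u_0(y(0))$ gives existence.

For $\alpha\ge1/2$, add a constant to make a given bounded solution nonnegative. By the superposition principle \cite{AC}, it is then the family of marginals of a measure on integral curves of $b$. These curves are unique for almost every initial point, which gives uniqueness.

Let $\alpha<1/2$, and take $f$ as in Theorem \ref{thm3}(c). For almost every $b$ we can construct $\Pi$ along a sequence on which $\cD_\kappa(f,T)\ge c>0$. Let $\theta(x)$ be the conditional expectation of $f(y(T))$ under $\Pi$ given $y(0)=x$. It is the weak limit of $\theta_T^\kappa$, so $\|\theta\|^2\le\|f\|^2-c$. The choice $F(y)=f(y(T))-\theta(y(0))$ gives a bounded weakly continuous solution with $u_0=0$ and $\int fu_T\,dx=\|f\|^2-\|\theta\|^2>0$. Any multiple of it can be added to a given solution.
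\end{proof}

\appendix

\section{Framework}\label{frame}

\subsection{White noise representation of the drift}

Let $W$ be a Gaussian white noise with intensity $\mm$ on the labels with $\xi\in\T^d$ and $\ell>0$, and let $h_q^{\rm per}=\sum_{k\in\Z^d}h_q(\cdot+2\pi k)$. The field
\[
b=\int\ell^\alpha h^{\rm per}_q\,W(dq)
\]
is centred, Gaussian and stationary, with spatial mean zero. We have $\sum_{i<j}(e_ik_j-e_jk_i)^{\otimes2}=|k|^2I-k\otimes k$. So the $k$th Fourier coefficient of $b$ has covariance
\[
(2\pi)^{-d}\big(|k|^2I-k\otimes k\big)\int_0^\infty\ell^{d+1+2\alpha}|\hat\phi(\ell k)|^2\,d\ell .
\]
As $\phi$ is radial, this is the coefficient in \eqref{cov} once $\phi$ is multiplied by a suitable constant. For $b_L$ the integral runs over $\ell>L$. This multiplies the coefficient by a positive, rapidly decreasing function of $L|k|$ which is at most one. Hence $b_L$ is smooth and
\begin{equation}\label{large}
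\EE|\nabla^kb_L(x)|^2\le C_kL^{2(\alpha-k)},\qquad k\ge1 .
\end{equation}

\subsection{Local units}

Choose a $\cG_L$-measurable rotation $O$ with $Oe_1=v_L/|v_L|$. In local units a path $X$ becomes $L^{-1}O^{-1}X(L\,\cdot/|v_L|)$, and the drift becomes $|v_L|^{-1}O^{-1}b(LO\,\cdot)$. Let $\chi$ be a fixed smooth function, equal to one on the unit ball and supported in $\{|x|\le2\}$. We set
\[
g(x)=\chi(x)\,L^{-\alpha}O^{-1}\big(b_L(LOx)-v_L\big).
\]

Regard $W$ as a white noise in $(\xi,\ell)$ with values in the antisymmetric matrices, so that an eddy is such a matrix applied to $\nabla\phi((x-\xi)/\ell)$. Restrict $W$ to $\{|\xi|\le10L,\ \ell\le L\}$; note that $10L<\pi$. Define $W'$ by the change of variables $(\xi,\ell)\mapsto(O^{-1}\xi/L,\ell/L)$ and conjugation of the values by $O$. The first operation preserves $\ell^{-d-1}d\xi\,d\ell$, and the second is an isometry. So $W'$ is a white noise with intensity $\mm$, independent of $\cG_L$. Every eddy of size at most one that meets the unit ball has $|\xi|\le2$ and $\xi_1-\ell\le1$. This gives the assertion following \eqref{V}.

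\subsection{It\^o's formula along the moving plane}

In the coordinates $(s,\xi^\perp,\ell)$, with $s=\xi_1-\ell$, we have $\mm(dq)=ds\,\mm_s(dq)$. Thus $W'$ is a cylindrical Wiener process in the variable $s$. For $\delta>0$, the process $V^s_\delta-e_1$ is a continuous Gaussian martingale in the Hilbert space $H^k(\R^d;\R^d)$, for every $k$. Take $k>d/2+4$.

For a field $U$ with $U-e_1$ in this space, let $F(U)$ be the value at time $8$ of the solution of $Y(t)=x+\int_0^tU(Y)\,dt'+w(t)$. By the classical theorem on dependence on parameters and Gronwall's inequality, $F$ has three derivatives that are bounded on bounded sets. They are given by the variational equations. It\^o's formula in Hilbert space holds for functions whose first two derivatives are uniformly continuous on bounded sets \cite[Chapter 4]{DZ}. Here it reads
\begin{equation}\label{ito}
dF(V^s_\delta)=\lambda\int\ell^\alpha DF(V^s_\delta)[h_q]\,W'(ds,dq)+\frac{\lambda^2}2\int\ell^{2\alpha}D^2F(V^s_\delta)[h_q,h_q]\,\mm_s(dq)\,ds,
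\end{equation}
where the integrals run over the labels in \eqref{V} with $\xi_1-\ell=s$.

\section{Technical results}

\begin{lemm}\label{moments}
There are random variables $\Xi_L\ge1$ with $\sup_L\EE\,\Xi_L^p<\infty$ for all $p$, such that \eqref{reg} and \eqref{reg2} hold. For $\alpha'<\alpha$ the norm $\|b\|_{C^{\alpha'}}$ has all moments. Almost surely, as $\delta\to0$ along dyadic numbers, $b_\delta\to b$ uniformly and $(b-b_\delta)\cdot\nabla=\operatorname{div}(A_\delta\nabla\,\cdot)$ for antisymmetric matrix fields with $\|A_\delta\|_\infty=O(\delta^{1+\beta})$.
\end{lemm}

\begin{proof}
Let $U^s_j$ be the part of the integral in \eqref{V}, with $\delta=0$, over $2^{-j-1}<\ell\le2^{-j}$. It is supported in $\{|x|\le11\}$. For fixed $x$, the process $s\mapsto\nabla^kU^s_j(x)$ is a Gaussian martingale with variance at most $C2^{2j(k-\alpha)}$. For $p>d$, Sobolev's inequality at scale $2^{-j}$ states that
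\[
\|F\|_\infty^p\le C_p2^{jd}\int\big(|F|^p+2^{-jp}|\nabla F|^p\big)dx .
\]
With Doob's inequality it gives $\EE\sup_s\|\nabla^kU^s_j\|^p_\infty\le C_p2^{jd+jp(k-\alpha)}$. Summing over $j$ with $p$ large, we find that
\[
\Xi'=\sup_{j\ge0}\ \max_{0\le k\le3}\ \sup_s\ 2^{j(\beta-k)}\|\nabla^kU^s_j\|_\infty
\]
has all moments. By \eqref{large} and Sobolev's inequality, so has $\|g\|_{C^3}$, uniformly in $L$.

The block $U_j^s$ vanishes on $\{x_1\ge s+2^{1-j}\}$, and it occurs in $V^s_\delta$ only if $\delta\le2^{-j}$. So it contributes at $x$ only if $\delta+(x_1-s)_+\le3\cdot2^{-j}$. Summing the geometric series gives \eqref{reg} and \eqref{reg2} with $\Xi_L=C(1+\Xi'+\|g\|_{C^3})$.

The same estimates hold for the dyadic blocks of $b$ on the torus, with any $\alpha'<\alpha$ in place of $\beta$. This proves the assertions about $b$ and $b_\delta$. Finally, $h_q\cdot\nabla=\operatorname{div}(A_q\nabla\,\cdot)$ with $A_q=\ell\,\phi((\cdot-\xi)/\ell)(e_j\otimes e_i-e_i\otimes e_j)$. We put $A_\delta=\int_{\{\ell\le\delta\}}\ell^\alpha A_q^{\rm per}\,W(dq)$. Its $j$th block satisfies the same estimate with an additional factor $2^{-j}$.
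\end{proof}

\begin{lemm}\label{kraich}
Let $\alpha<1/2$. For $z\in e_1^\perp$ put $I_q(z)=\int_\R h_q(z+te_1)^\perp\,dt$, which does not depend on $\xi_1$. Then
\[
\sum_{i<j}\int_0^\infty\int_{\R^{d-1}}\big(I_q(z)-I_q(0)\big)^{\otimes2}\,\ell^{2\alpha-d-1}\,d\xi^\perp d\ell
\]
equals the matrix $S(z)$ in \eqref{S}, for some $c_0>0$.
\end{lemm}

\begin{proof}
Let $\Phi(z)=\int_\R\phi(z+te_1)\,dt$. This is a non-zero radial function on $\R^{d-1}$ with compact support. If $i=1$, then $h_q^\perp$ is a derivative in $x_1$, so $I_q=0$. If $i\ge2$, then
\[
I_q(z)=\ell\,(e_i\partial_j\Phi-e_j\partial_i\Phi)\big((z-\xi^\perp)/\ell\big),
\]
which is a non-zero divergence-free field on $\R^{d-1}$. Such pairs $(i,j)$ exist because $d\ge3$.

The integral over $\xi^\perp$ is at most $C\ell^{2\alpha-2}\min(\ell,|z|)^2$. This is integrable in $\ell$ because $\alpha<1/2$. The resulting matrix is therefore nonnegative, non-zero for $z\ne0$, and homogeneous of degree $1+2\alpha$. It is also equivariant under the orthogonal group of $\R^{d-1}$. So it has the form
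\[
|z|^{1+2\alpha}\big(c_0\,\hat z\otimes\hat z+c_1(I-\hat z\otimes\hat z)\big),\qquad c_0,c_1\ge0,\quad c_0+c_1>0 .
\]
Expand the square under the integral over $\xi^\perp$. The two pure terms do not depend on $z$. In each mixed term, a shift of $\xi^\perp$ lets us place the dependence on $z$ in either factor. Hence the matrix is divergence free. This means that $(1+2\alpha)c_0+(d-2)(c_0-c_1)=0$, which is \eqref{S}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} L. Ambrosio, G. Crippa, \emph{Continuity equations and ODE flows with non-smooth velocity}. Proc. Roy. Soc. Edinburgh Sect. A 144 (2014), 1191--1244.

\bibitem{AV} S. Armstrong, V. Vicol, \emph{Anomalous diffusion by fractal homogenization}. Ann. PDE 11 (2025).

\bibitem{BB} R. Bafico, P. Baldi, \emph{Small random perturbations of Peano phenomena}. Stochastics 6 (1982), 279--292.

\bibitem{BDMP} D. R. Ba\~nos, S. Duedahl, T. Meyer-Brandis, F. Proske, \emph{Construction of Malliavin differentiable strong solutions of SDEs under an integrability condition on the drift without the Yamada--Watanabe principle}. Ann. Inst. H. Poincar\'e Probab. Statist. 54 (2018), 1464--1491.

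\bibitem{BGK} D. Bernard, K. Gaw\c{e}dzki, A. Kupiainen, \emph{Slow modes in passive advection}. J. Stat. Phys. 90 (1998), 519--569.

\bibitem{CCS} M. Colombo, G. Crippa, M. Sorella, \emph{Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence}. Ann. PDE 9 (2023).

\bibitem{CHR} M. Colombo, E. Hess-Childs, K. Rowan, \emph{Effective Lagrangian regularity and the uniqueness threshold for random H\"older velocity fields}. arXiv:2608.05931 (2026).

\bibitem{DZ} G. Da Prato, J. Zabczyk, \emph{Stochastic Equations in Infinite Dimensions}, 2nd ed. Cambridge University Press (2014).

\bibitem{Da} A. M. Davie, \emph{Uniqueness of solutions of stochastic differential equations}. Int. Math. Res. Not. (2007), rnm124.

\bibitem{DEIJ} T. D. Drivas, T. M. Elgindi, G. Iyer, I.-J. Jeong, \emph{Anomalous dissipation in passive scalar transport}. Arch. Ration. Mech. Anal. 243 (2022), 1151--1180.

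\bibitem{DE} T. D. Drivas, G. L. Eyink, \emph{A Lagrangian fluctuation--dissipation relation for scalar turbulence. Part I}. J. Fluid Mech. 829 (2017), 153--189.

\bibitem{EB} G. L. Eyink, D. Benveniste, \emph{Suppression of particle dispersion by sweeping effects in synthetic turbulence}. Phys. Rev. E 87 (2013), 023011.

\bibitem{Fl} F. Flandoli, \emph{Random Perturbation of PDEs and Fluid Dynamic Models}. Lecture Notes in Math. 2015, Springer (2011).

\bibitem{HR} E. Hess-Childs, K. Rowan, \emph{Sharp pathwise nonuniqueness for additive SDEs}. arXiv:2604.23883 (2026).

\bibitem{JS} C. J. P. Johansson, M. Sorella, \emph{Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field}. arXiv:2409.03599 (2024).

\bibitem{KP} H. Kesten, G. C. Papanicolaou, \emph{A limit theorem for turbulent diffusion}. Comm. Math. Phys. 65 (1979), 97--128.

\bibitem{KR} N. V. Krylov, M. R\"ockner, \emph{Strong solutions of stochastic equations with singular time dependent drift}. Probab. Theory Related Fields 131 (2005), 154--196.

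\bibitem{LR} Y. Le Jan, O. Raimond, \emph{Integration of Brownian vector fields}. Ann. Probab. 30 (2002), 826--873.

\bibitem{LZ} D. Luo, G. Zhao, \emph{Strong solvability and its failure for critical SDEs}. arXiv:2610.41128 (2026).

\bibitem{PP} A. Pilipenko, F. Proske, \emph{On a selection problem for small noise perturbation in the multidimensional case}. Stoch. Dyn. 18 (2018), 1850045.

\bibitem{RZ} M. R\"ockner, G. Zhao, \emph{SDEs with critical time dependent drifts: strong solutions}. Probab. Theory Related Fields 192 (2025), 1071--1111.

\bibitem{Sh} A. V. Shaposhnikov, \emph{Some remarks on Davie's uniqueness theorem}. Proc. Edinb. Math. Soc. 59 (2016), 1019--1035.

\bibitem{TD} D. J. Thomson, B. J. Devenish, \emph{Particle pair separation in kinematic simulations}. J. Fluid Mech. 526 (2005), 277--302.

\bibitem{Ve} A. Yu. Veretennikov, \emph{Strong solutions and explicit formulas for solutions of stochastic integral equations}. Mat. Sb. 111 (1980), 434--452.

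\bibitem{VZ} F. Viens, J. Zhang, \emph{A martingale approach for fractional Brownian motions and related path dependent PDEs}. Ann. Appl. Probab. 29 (2019), 3489--3540.

\bibitem{Zv} A. K. Zvonkin, \emph{A transformation of the phase space of a diffusion process that will remove the drift}. Mat. Sb. 93 (1974), 129--149.

\end{thebibliography}

\end{document}
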